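\documentclass[aip,jmp,onecolumn,eqsecnum,amsmath,amssymb,reprint]{revtex4-2}
\usepackage{amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathbb{M}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{Szeg\H{o}-type asymptotics for arbitrary bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the logarithmically enhanced term in the Szeg\H{o}-type asymptotics of the spatially truncated Fermi projection of $-\Delta+V$, for every bounded potential $V$ and in every dimension. No decay, periodicity, ergodicity or smoothness is assumed. The term is a sum over the transmission eigenvalues of the boundary, integrated over logarithmic scales. The remainder is $o(L^{d-1}\ln L)$, locally in $L^1$ with respect to the Fermi energy. For star-shaped regions and most $L$, only the transmission eigenvalues near $1$ contribute. Hence Widom's functional, and with it the proportionality between entanglement entropy and particle-number variance, is common to all bounded potentials. As applications we prove the Eisler--Peschel interface formula in every dimension, and an averaged stability of the free asymptotics under potentials decaying like $|x|^{-2/3}$.
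\end{abstract}

\maketitle

\section{Introduction and Results}

Szeg\H{o}'s limit theorems describe how a Toeplitz determinant grows with the size of the matrix. If the symbol has a jump, the second term of the expansion acquires a logarithm \cite{FH,LW}. Widom \cite{Widom} conjectured the multi-dimensional version of this phenomenon, and Sobolev \cite{Sobolev} proved it. Gioev and Klich \cite{GK} observed that it governs the entanglement entropy of the free Fermi gas.

Let $H=-\Delta+V$ act in $L^2(\R^d)$ with a bounded real potential $V$, and let $H_0:=-\Delta$. For a bounded set $\Lambda\subset\R^d$, its dilates $\Lambda_L:=L\Lambda$ and a Fermi energy $E$, we put
\begin{equation}
P_L(E):=1_{\Lambda_L}1_{<E}(H)1_{\Lambda_L}.
\end{equation}
For $V=0$, $E>0$ and a piecewise smooth domain, Leschke, Sobolev and Spitzer \cite{LSS} proved
\begin{equation}\label{eq:free}
\tr h(P_L(E))=h(1)\tr P_L(E)+\Sigma_0(E)I(h)|\partial\Lambda|L^{d-1}\ln L+o(L^{d-1}\ln L)
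\end{equation}
for a large class of test functions $h$. Here $\Sigma_0(E):=2(2\pi)^{1-d}|\{k\in\R^{d-1}:|k|^2<E\}|$, and
\begin{equation}
I(h):=\frac1{4\pi^2}\int_0^1\d\lambda\,\frac{h(\lambda)-\lambda h(1)}{\lambda(1-\lambda)}
\end{equation}
is Widom's functional. See \cite{KL} for recent refinements.

What becomes of \eqref{eq:free} for $V\ne0$ has been studied model by model. The logarithm disappears in regimes of localisation \cite{EPS,PS}, but there is a logarithmic lower bound at the critical energy of the random dimer model \cite{MPS}. The exact coefficient is known for smooth periodic potentials in one dimension \cite{PfS}. For smooth confining potentials in the semiclassical limit it was found recently by Ma and Zheng \cite{MZ}, following the variance asymptotics of Deleporte and Lambert \cite{DL}. M\"uller and Schulte \cite{MS20,MS23} showed that a compactly supported potential leaves \eqref{eq:free} unchanged, provided $h$ is sufficiently regular at $0$ and $1$. They also pointed out in \cite{MS23} that no general method was available for a two-term asymptotics of $H$.

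Two predictions from physics indicate what a general answer must contain. Eisler and Peschel \cite{EP,PE} found that a partially transmitting defect at the boundary of an interval replaces $I(h)$ by a different functional, see also \cite{CMV1}. Calabrese, Mintchev and Vicari \cite{CMV2} argued that, in the absence of such defects, the ratio of entanglement entropy to particle-number variance in a Fermi gas is universal.

In this paper we prove a two-term asymptotics for \emph{all} bounded potentials and derive versions of both predictions from it. The price of this generality is that remainders are estimated in $L^1$ with respect to $E$.

\begin{ass}\label{ass}
The set $\Lambda\subset\R^d$ is bounded and Borel. We use one of the following two conditions.
\begin{enumerate}
\item[(i)] The $r$-neighbourhood of $\partial\Lambda$ has volume $O(r)$ as $r\searrow0$.
\item[(ii)] $\Lambda=\{\gamma<1\}$, where $\gamma:\R^d\to[0,\infty[$ is Lipschitz, positively homogeneous of degree one and vanishes only at the origin.
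\end{enumerate}
\end{ass}

\begin{remark}
Lipschitz domains satisfy (i). Bounded convex domains containing the origin satisfy (ii), and (ii) implies (i).
\end{remark}

\begin{definition}\label{def}
(i) $\HH$ is the set of $h\in C([0,1])$ such that $h(\lambda)=O(\lambda^\alpha)$ and $h(1)-h(1-\lambda)=O(\lambda^\alpha)$ as $\lambda\searrow0$, for some $\alpha>0$. For $h\in\HH$ and $\tau\in[0,1]$ let
\begin{equation}
I_\tau(h):=\frac1{8\pi^2}\int_0^1\d y\,\frac{h(\lambda_+)+h(\lambda_-)-h(1)}{y(1-y)},
\qquad\lambda_\pm:=\frac{1\pm\sqrt{1-4\tau y(1-y)}}2 .
\end{equation}
Thus $I_0=0$ and $I_1=I$.

(ii) For $z=E+i\eta$ with $\eta>0$, the \emph{transmission eigenvalues} $\tau_j(z,L)$ are the squared singular values, in non-increasing order, of the compact operator
\begin{equation}\label{eq:transm}
2\eta\,1_{\Lambda_L^c}(H-z)^{-1}1_{\Lambda_L}.
\end{equation}

(iii) $\mathcal F$ is the set of smooth non-decreasing $f:\R\to\R$ that are constant near $+\infty$.
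\end{definition}

Up to a phase, \eqref{eq:transm} is a block of the unitary operator $(H-\bar z)(H-z)^{-1}$, so $0\le\tau_j\le1$. One may think of $\tau_j$ as the probability of crossing $\partial\Lambda_L$ in the $j$th channel, for a particle of energy $E$ and lifetime $1/\eta$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge1$, let $V\in L^\infty(\R^d)$ be real and let $\Lambda$ satisfy Assumption~\ref{ass}(i). For every $h\in\HH$,
\begin{equation}\label{eq:main}
\tr h(P_L(E))=h(1)\tr P_L(E)+2\int_{1/L}^1\frac{\d\eta}\eta\sum_{j:\,\tau_j(E+i\eta,L)>\eta}I_{\tau_j(E+i\eta,L)}(h)+R_L(E),
\end{equation}
where, for every bounded interval $J$,
\begin{equation}
\int_J\d E\,|R_L(E)|=o(L^{d-1}\ln L)\qquad\text{as }L\to\infty .
\end{equation}
The estimate is uniform for $V$ in bounded subsets of $L^\infty(\R^d)$.
\end{theorem}

Our second theorem says that partial transmission is exceptional, whatever the potential. It also expresses the coefficient through the Heisenberg motion of the position. We write $s(\lambda):=\lambda(1-\lambda)$, so that $\Var(E,L):=\tr s(P_L(E))$ is the variance of the particle number in $\Lambda_L$. The Schatten (quasi-)norms are denoted by $\|\cdot\|_p$.

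\begin{theorem}\label{thm:univ}
Let $V\in L^\infty(\R^d)$ be real, let $\Lambda$ satisfy Assumption~\ref{ass}(ii) and let $h\in\HH$.

(i) For every bounded interval $J$,
\begin{equation}\label{eq:univ}
\frac1L\int_L^{2L}\d\ell\int_J\d E\,\Big|\tr h(P_\ell(E))-h(1)\tr P_\ell(E)-4\pi^2I(h)\Var(E,\ell)\Big|=o(L^{d-1}\ln L).
\end{equation}

(ii) Let $h(1)=0$ and $f\in\mathcal F$, and let $X$ be multiplication by $\min\{\max\{\gamma,L\},2L\}$. Then
\begin{align}
\mathcal S_L(H)&:=\int_L^{2L}\d\ell\int_\R\d E\,f'(E)\tr h(P_\ell(E))\notag\\
&\phantom{:}=2\pi I(h)\int_1^L\frac{\d t}{t^2}\,\big\|e^{itf(H)}Xe^{-itf(H)}-X\big\|_1+o(L^d\ln L).\label{eq:motion}
\end{align}
\end{theorem}

\begin{remarks}
(i) The second term in \eqref{eq:main} is $O(L^{d-1}\ln L)$ in $L^1(J)$. The condition $\tau_j>\eta$ only removes a tail caused by the unbounded kinetic energy. No lower bound on the H\"older exponent of $h$ is needed, and no symmetry of $h$.

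(ii) Formula \eqref{eq:motion} makes precise how the enhancement depends on dynamical delocalisation. Each dyadic range of times between $1$ and $L$ contributes in proportion to the mean speed of the motion over such times.

(iii) We make no claim about an individual Fermi energy. If the second term in \eqref{eq:main} is $o(L^{d-1}\ln L)$, the theorem shows this, but it does not identify the smaller true order.

(iv) Logarithmic trace asymptotics for products of spectral projections of a \emph{fixed} pair of operators were obtained in \cite{GKMO,FP} from boundary values of resolvents. That is not possible here, because the pair changes with $L$ and the number of channels diverges. We use the concavity of $\ln\det$ instead. It shows that on most scales the problem agrees with a dilation-invariant model, which is diagonalised by the Mellin transform as in \cite{LW}.
\end{remarks}

We give three applications. Let $h_\alpha(\lambda):=(1-\alpha)^{-1}\ln[\lambda^\alpha+(1-\lambda)^\alpha]$ for $\alpha>0$, with $h_1$ defined as the limit. The R\'enyi entanglement entropy of the ground state is $S_\alpha(E,L):=\tr h_\alpha(P_L(E))$, and $I(h_\alpha)=(1+\alpha)/(24\alpha)$, see \cite{LSS}.

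\begin{corollary}\label{cor:entropy}
Let $V\in L^\infty(\R^d)$ be real, $\alpha>0$ and $J$ a bounded interval. Under Assumption~\ref{ass}(ii) there is a set of $L$ of density one along which
\begin{equation}\label{eq:ratio}
\int_J\d E\,\Big|S_\alpha(E,L)-\frac{\pi^2}6\Big(1+\frac1\alpha\Big)\Var(E,L)\Big|=o(L^{d-1}\ln L).
\end{equation}
Under Assumption~\ref{ass}(i), and along all $L$, the positive part of $\frac{\pi^2}3\Var(E,L)-S_1(E,L)$ is $o(L^{d-1}\ln L)$ in $L^1(J)$.
\end{corollary}

Next, a partially transmitting boundary does change the functional. For $d=1$ the following formula is the one found in \cite{EP,PE,CMV1}.

\begin{corollary}\label{cor:interface}
Let $\Lambda={}]0,1[^d$ and $V(x)=V_1(x_1)$, with $V_1$ real, bounded and compactly supported. Let $\tau(\mathcal E)$ be the transmission probability of $-\d^2/\d x^2+V_1$ at energy $\mathcal E>0$. For $h\in\HH$ we have, in $L^1_{\mathrm{loc}}(\d E)$,
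\begin{equation}
\lim_{L\to\infty}\frac{\tr h(P_L(E))-h(1)\tr P_L(E)}{L^{d-1}\ln L}
=\frac2{(2\pi)^{d-1}}\int_{|k|^2<E}\d k\,\big[I_{\tau(E-|k|^2)}(h)+(2d-1)I(h)\big].
\end{equation}
\end{corollary}

Finally, we return to the stability question of \cite{MS23}.

\begin{corollary}\label{cor:decay}
In Theorem~\ref{thm:univ}(ii), let $h$ be real with $I(h)\neq0$, and let $f$ be non-constant on $]0,\infty[$. If $V$ tends to zero at infinity, then $\limsup_{L\to\infty}\mathcal S_L(H)/\mathcal S_L(H_0)\le1$. If $V(x)=O(|x|^{-\beta})$ with $\beta>0$, then
\begin{equation}
\liminf_{L\to\infty}\mathcal S_L(H)/\mathcal S_L(H_0)\ge\min\{1,3\beta/2\}.
\end{equation}
\end{corollary}

Thus all averaged R\'enyi entropies are stable under every potential decaying like $|x|^{-2/3}$. We do not know whether this exponent is optimal.

\section{Proof of Theorem~\ref{thm:main}}

We use freely that $\|\cdot\|_p^p$ is subadditive for $p\le1$, and that
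\begin{equation}\label{eq:lip}
\|[\psi(A),B]\|_2\le\operatorname{Lip}(\psi)\,\|[A,B]\|_2
\end{equation}
for self-adjoint $A$ and bounded $B$, see \cite{BS}. Constants $C$ do not depend on $L$. Theorem~\ref{thm:main} is a consequence of the following abstract result, in which $N$ plays the role of the surface area.

\begin{theorem}\label{thm:abs}
For each $L\ge2$ let $A$ be a self-adjoint operator with $\|A\|\le c$ on a separable Hilbert space $\mathcal H$, let $Q$ be an orthogonal projection and let $N>0$. Put $K:=i[A,Q]$, $a:=\max\sigma(A)$ and $\Pi:=1_{<a}(A)$. Assume that, for every $p\in{}]0,1]$,
\begin{equation}\label{eq:hyp}
\|K\|_p^p\le c_pN,\qquad\|\Pi Q\|_p^p\le c_pNL,
\end{equation}
with $c,c_p$ independent of $L$. For $z=E+i\eta$ and $t\in\R$ define
\begin{equation}
U_z:=(A-\bar z)(A-z)^{-1},\qquad D_z:=U_zQU_z^*-Q,\qquad\Delta_t:=e^{itA}Qe^{-itA}-Q .
\end{equation}
Then, for $h\in\HH$ with $h(1)=0$ and every bounded interval $J$,
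\begin{gather}
\int_J\d E\,\Big|\tr h(Q1_{<E}(A)Q)-\int_{1/L}^1\frac{\d\eta}\eta\,\tr I_{D_z^2}(h)\Big|=o(N\ln L),\label{eq:static}\\
\int_\R\d E\,\tr h(Q1_{<E}(A)Q)=2\pi\int_1^L\frac{\d t}{t^2}\,\tr I_{\Delta_t^2}(h)+o(N\ln L).\label{eq:dynamic}
\end{gather}
\end{theorem}

Here $I_B(h)$ is the function $\tau\mapsto I_\tau(h)$ applied to the operator $B$. Since the family $(A,Q,N)$ is arbitrary, the errors are automatically uniform over all data with the same constants $c,c_p$.

For $h\in\HH$ with $h(1)=0$ we always fix $q\in{}]0,1/2[$ smaller than the exponent $\alpha$ in Definition~\ref{def}. By dominated convergence, $\tau^{-q}I_\tau(h)$ is then continuous on $[0,1]$ and vanishes at $0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subtracting $h(1)\,\mathrm{id}$, we may assume $h(1)=0$. We first check \eqref{eq:hyp} for $A=f(H)$ with any $f\in\mathcal F$, for $Q=1_{\Lambda_L}$ and $N=L^{d-1}$. Let $\Gamma_n:=n+[0,1[^d$ for $n\in\Z^d$. For all $p,k>0$ and $E'\in\R$,
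\begin{equation}\label{eq:local}
\|1_{\Gamma_n}1_{<E'}(H)\|_p\le C,\qquad\|1_{\Gamma_n}(A-a)1_{\Gamma_m}\|_p\le C(1+|n-m|)^{-k},
\end{equation}
with constants that depend on $V$ only through $\|V\|_\infty$. The first bound is Lemma~B.1 in \cite{DGM}. The second holds in operator norm by \cite{GeKl}, because $f-a$ agrees on $\sigma(H)$ with a function in $C_c^\infty(\R)$. It extends to all $p$ by the first bound and $\|B\|_p^p\le\|B\|^{p/2}\|B\|_{p/2}^{p/2}$. For fixed $n-m$, there are at most $C(1+|n-m|)L^{d-1}$ pairs such that $\Gamma_m$ meets $\Lambda_L$ and $\Gamma_n$ meets $\Lambda_L^c$. Summing over cubes gives \eqref{eq:hyp}.

Now choose $f$ with $f(x)=x$ for $x\le\sup J+8$. Then $1_{<E}(A)=1_{<E}(H)$ for $E\in J$. With $Q^\perp:=1-Q$,
\[
D_z^2=QU_zQ^\perp U_z^*Q+Q^\perp U_zQU_z^*Q^\perp .
\]
Since $H$ commutes with complex conjugation, $QU_zQ^\perp$ and $Q^\perp U_zQ$ have the same singular values $\sigma_j$. Hence $\tr I_{D_z^2}(h)=2\sum_jI_{\sigma_j^2}(h)$.

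For $E\in J$ we have $\|(A-z)^{-1}-(H-z)^{-1}\|\le1/4$, and therefore $|\sigma_j-\sqrt{\tau_j}|\le\eta/2$. If $\tau_j\le\eta$, then $\sigma_j\le2\sqrt\eta$. If $\tau_j>\eta$, then $|\sigma_j/\sqrt{\tau_j}-1|\le\sqrt\eta/2$. In both cases the uniform continuity of $\tau^{-q}I_\tau(h)$ gives
\[
\big|1_{\{\tau_j>\eta\}}I_{\tau_j}(h)-I_{\sigma_j^2}(h)\big|\le\epsilon(\eta)\,\sigma_j^{2q},
\]
where $\epsilon$ is bounded and $\epsilon(\eta)\to0$ as $\eta\searrow0$. The theorem follows from \eqref{eq:static} and \eqref{eq:apD} below.
\end{proof}

We introduce some notation for the proof of Theorem~\ref{thm:abs}. We drop the index $z$ and put $Q_n:=U^nQU^{-n}$, so that $D=Q_1-Q_0$. Let
\begin{equation}
\M[\,\cdot\,]:=\frac1{N\ln L}\int_\R\d E\int_{1/L}^1\frac{\d\eta}\eta\,[\,\cdot\,].
\end{equation}
For operator-valued or scalar functions of $z$, we write $Y\simeq Y'$ if $\M\|Y-Y'\|_1\to0$ as $L\to\infty$. We identify $\R$ with $\T\setminus\{1\}$ through $u=(x+i)/(x-i)$. Under this identification, $\psi(U)$ means $\psi((A-E)/\eta)$ for a function $\psi$ of $x$.

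For each $z$ we define a \emph{model} on $L^2(\T)\otimes\mathcal H$. Let $\widehat U$ be multiplication by $u$, and let
\begin{equation}
\widehat Q:=\mathcal P\otimes Q_0+(1-\mathcal P)\otimes Q_1,
\end{equation}
where $\mathcal P$ projects onto the closed span of the $u^n$ with $n\ge0$. The unitary map $\psi\mapsto\pi^{-1/2}(x-i)^{-1}\psi$ from $L^2(\T)$ to $L^2(\R)$ turns $\mathcal P$ into $1_{<0}(\mathsf k)$, where $\mathsf k:=-i\,\d/\d x$.

A \emph{word} is a finite product of factors $Q$ and $\psi(U)$, with $\psi$ bounded on $\T$ and continuous on $\T\setminus\{\pm1\}$. A hat on an expression means that $(U,Q)$ is replaced by $(\widehat U,\widehat Q)$. Finally, let $g(x):=x/(1+x^2)=\frac12\operatorname{Im}u$. Then
\begin{equation}\label{eq:g}
\int_0^\infty\frac{\d x}x\,g(x)^2=\frac12,\qquad\int_\R\d x\,g(x)^2=\frac\pi2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
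The proof has three steps and relies on Lemmas~\ref{lem:apriori} and~\ref{lem:model} below.

\emph{Step (i). Formula \eqref{eq:static} for polynomials, with $J=\R$.}
Let $P:=1_{<E}(A)$ and $M:=[P,Q]$. Then $MP=(1-P)M$, $MQ=(1-Q)M$ and $s(PQP)=M^*MP$. Since $h$ is divisible by $s$, we get $h(PQP)=M^*wM$ with a linear combination $w$ of words. Put $Z:=Mg(U)$ and
\[
\rho(z):=2\tr\big\{g(U)h(PQP)g(U)\big\}=2\tr Z^*wZ .
\]
The operators $QPQ$ and $PQP$ have the same non-zero spectrum. Thus \eqref{eq:g} gives
\[
\tr h(QPQ)=\int_0^\infty\frac{\d\eta}\eta\,\rho(E+i\eta).
\]

We discard the two tails of this integral. Note that $\rho=0$ unless $-c\le E\le a$. We have $Z=[Pg(U),Q]-P[g(U),Q]$, and both $g$ and $1_{<0}\,g$ are $1$-Lipschitz on $\R$. So \eqref{eq:lip} gives $|\rho|\le C\eta^{-2}\|K\|_2^2\le C\eta^{-2}N$. On the other hand, $|h(\lambda)|\le C\lambda$ and $P\le\Pi$ imply
\[
\int_\R\d E\,|\rho|\le C\int_\R\d E\,\tr\{Q\Pi g(U)^2\Pi Q\}\le C\eta NL .
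\]
Hence the ranges $\eta>1$ and $\eta<1/L$ contribute $O(N)$ in $L^1(\d E)$. On the remaining range, Lemma~\ref{lem:model} gives $\rho\simeq\widehat\rho$.

It remains to compute $\widehat\rho$. The compression of $\mathcal P$ to $L^2(]-\infty,0[)$ commutes with dilations. In the variable $r=\ln|x|$ it is convolution with $\frac12\delta(r)\pm\mathrm{p.v.}\,(4\pi i\sinh(r/2))^{-1}$. With a suitable orientation of the dual variable $\xi$, its Fourier multiplier is $y(\xi)=(1+e^{2\pi\xi})^{-1}$. Therefore $\widehat P\widehat Q\widehat P$ has the multiplier $B_y:=yQ_0+(1-y)Q_1$. By \eqref{eq:g},
\[
\widehat\rho=\frac1{2\pi}\int_\R\d\xi\,\tr h(B_{y(\xi)})=\frac1{4\pi^2}\int_0^1\frac{\d y}{y(1-y)}\,\tr h(B_y).
\]
We have $s(B_y)=y(1-y)D^2$, so $\widehat\rho=\tr I_{D^2}(h)$ for $h=s^n$. For $h=(2\,\mathrm{id}-1)s^n$ we write
\[
2B_y-1=(Q_0+Q_1-1)+(1-2y)D .
\]
The first term anticommutes with $D$, so its product with $D^{2n}$ has trace zero. The second term is odd under $y\mapsto1-y$. Thus $\widehat\rho=0=\tr I_{D^2}(h)$ in this case. These two families span the polynomials vanishing at $0$ and $1$.

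\emph{Step (ii). Formula \eqref{eq:dynamic} for polynomials.}
Let $t=1/\eta$, $\phi(x)=e^{-ix}$ and $M:=[\phi(U),Q]$. Then $M^*M=\Delta_t^2$, so $\Delta_t^{2n}=M^*(MM^*)^{n-1}M$. In the model, $\phi$ translates $\mathsf k$ by one, so $\widehat M^*\widehat M=1_{[0,1]}(\mathsf k)\otimes D^2$. Lemma~\ref{lem:model} and \eqref{eq:g} give
\[
\tr\{g(U)\Delta_t^{2n}g(U)\}\simeq\tr\{g\,1_{[0,1]}(\mathsf k)\,g\}\,\tr D^{2n}=\tfrac14\tr D^{2n}.
\]
Since $\int\d E\,g(U)^2=\pi\eta/2$, we obtain for every $n\ge1$
\begin{equation}\label{eq:moments}
\int_\R\d E\int_{1/L}^1\frac{\d\eta}\eta\,\tr D_z^{2n}=2\pi\int_1^L\frac{\d t}{t^2}\,\tr\Delta_t^{2n}+o(N\ln L).
\end{equation}
For polynomial $h$, the function $I_\tau(h)$ is a polynomial in $\tau$ without constant term. So \eqref{eq:dynamic} follows from Step~(i).

\emph{Step (iii). General $h$.}
The function $h/s^q$ is continuous and vanishes at $0$ and $1$. By Weierstra\ss' theorem, for every $\varepsilon>0$ there is a polynomial $h_\varepsilon$, divisible by $s$, with $|h-h_\varepsilon|\le\varepsilon s^q$. Then
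\[
|\tr(h-h_\varepsilon)(QPQ)|\le\varepsilon\|[P,Q]\|_{2q}^{2q},\qquad|I_\tau(h-h_\varepsilon)|\le C\varepsilon\tau^q .
\]
By Lemma~\ref{lem:apriori}, replacing $h$ by $h_\varepsilon$ changes each term of \eqref{eq:static} and \eqref{eq:dynamic} by at most $C\varepsilon N\ln L$.
\end{proof}

The following three lemmas assume the hypotheses of Theorem~\ref{thm:abs}.

\begin{lemma}\label{lem:apriori}
Let $p\in{}]0,1]$, $\eta>0$, $t\ge1$ and let $J$ be a bounded interval. Then
\begin{gather}
\int_\R\d E\,\|D_z\|_1\le2\pi\|K\|_1,\qquad\int_J\d E\,\|D_z\|_p^p\le CN,\label{eq:apD}\\
\|\Delta_t\|_p^p\le CNt,\qquad\int_\R\d E\,\|[1_{<E}(A),Q]\|_p^p\le CN\ln L .\label{eq:apP}
\end{gather}
\end{lemma}

\begin{proof}
With $R:=(A-z)^{-1}$ we have $U=1+2i\eta R$, and hence
\begin{equation}\label{eq:D}
D=-2\eta\,RKR^* .
\end{equation}
Let $\kappa_j$ be the eigenvalues of $K$ and $e_j$ its normalised eigenvectors. Then $\|D\|_p^p\le\sum_j|\kappa_j|^p(2\eta\|Re_j\|^2)^p$ and $\int\d E\,2\eta\|Re_j\|^2=2\pi$. H\"older's inequality gives \eqref{eq:apD}.

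The function $t\mapsto\|\Delta_t\|_p^p=\|[e^{itA},Q]\|_p^p$ is subadditive. For $t\le1$ it is at most $CN$, by the exponential series. This is the first bound in \eqref{eq:apP}.

For the second bound, only $E\in[-c,a]$ matters. Choose $0\le\chi\in C_c^\infty(]-\infty,0[)$ with $\sum_{k\in\Z}\chi(2^kx)=1$ for $x<0$. Then $1_{<E}(A)=\sum_{k\ge k_0}\chi(U_{E+i2^{-k}})$ with a fixed $k_0$. The Fourier coefficients $\chi_n$ of $\chi$ on $\T$ decay rapidly, so
\[
\|[\chi(U),Q]\|_p^p\le\sum_n|\chi_n|^p|n|\,\|D\|_p^p\le C\|D\|_p^p .
\]
By \eqref{eq:apD}, the terms with $2^k\le L^{2/p}$ contribute $O(N\ln L)$. The sum of the remaining terms is a function $r_E(A)=r_E(A)\Pi$ with $0\le r_E\le1_{[E-CL^{-2/p},E[}$. For a unit vector $e$, H\"older's inequality gives $\int_{-c}^a\d E\,\|r_E(A)e\|^p\le C/L$. The singular value expansion of $\Pi Q$ then yields
\[
\int_{-c}^a\d E\,\|[r_E(A),Q]\|_p^p\le CL^{-1}\|\Pi Q\|_p^p\le CN .\qedhere
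\]
\end{proof}

The next lemma replaces all spectral information on $A$.

\begin{lemma}\label{lem:orth}
For every integer $n\ne0$ we have $\M\|DU^nD\|_1\le C_n(\ln L)^{-1/3}$.
\end{lemma}

\begin{proof}
Write $K=GSG$ with $G:=|K|^{1/2}$ and $S:=\operatorname{sgn}K$. Put
\[
W:=\sqrt{2\eta}\,RG,\qquad F(z):=W^*W,\qquad\Psi(z):=\tr\ln(1+F(z))\ge0 .
\]
Then $D=-WSW^*$ by \eqref{eq:D}, and $\int\d E\,\tr F=2\pi\|K\|_1$. In particular, $\psi(\eta):=\int\d E\,\Psi(E+i\eta)$ lies in $[0,CN]$.

For $\vartheta\in[0,2\pi]$ define $\zeta_\vartheta$ by $(\zeta_\vartheta-i)/(\zeta_\vartheta+i)=\frac12e^{i\vartheta}$, and let $z_\vartheta:=E+\eta\zeta_\vartheta$. The quotient of the Poisson kernels of the half-plane at $z_\vartheta$ and at $z$ is a Poisson kernel of the disc. Thus
\begin{equation}\label{eq:poisson}
F(z_\vartheta)=W^*k_\vartheta(U)W,\qquad k_\vartheta(u):=\sum_{m\in\Z}2^{-|m|}(e^{i\vartheta}u)^m\in[1/3,3].
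\end{equation}
We abbreviate $F=F(z)$ and denote the mean over $\vartheta$ by a bar. The operator
\[
Y_\vartheta:=(1+F)^{-1/2}\big(F(z_\vartheta)-F\big)(1+F)^{-1/2}
\]
has mean zero and spectrum in $[-2/3,2]$. On this interval $\ln(1+y)\le y-y^2/18$. Since $\Psi(z_\vartheta)-\Psi(z)=\tr\ln(1+Y_\vartheta)$, we get
\[
\mu(z):=\overline{\|Y_\vartheta\|_2^2}\le18\big(\Psi(z)-\overline{\Psi(z_\vartheta)}\big).
\]
Integration over $E$ turns $\Psi(z_\vartheta)$ into $\psi(b\eta)$ with $b=\operatorname{Im}\zeta_\vartheta\in[1/3,3]$. The integral over $\eta$ then telescopes:
\[
\Big|\int_{1/L}^1\frac{\d\eta}\eta\,\big(\psi(\eta)-\psi(b\eta)\big)\Big|
=\Big|\int_{1/L}^{b/L}\frac{\d\eta}\eta\,\psi(\eta)-\int_1^b\frac{\d\eta}\eta\,\psi(\eta)\Big|\le CN .
\]
Consequently $\M\mu\le C/\ln L$.

The $n$th Fourier coefficient of \eqref{eq:poisson} gives
\[
DU^nD=2^{|n|}\,B\,\overline{e^{-in\vartheta}Y_\vartheta}\,B^*,\qquad B:=WS(1+F)^{1/2}.
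\]
Here $BB^*\le WW^*+D^2$. Since $\|D\|\le1$ and $\|D\|_1\le\tr F$, it follows that $\|B\|_2^2\le2\tr F$. We use $\|DU^nD\|\le1$ and H\"older's inequality for Schatten norms to obtain
\[
\|DU^nD\|_1\le\|DU^nD\|_{2/3}^{2/3}\le C_n(\tr F)^{2/3}\mu^{1/3}.
\]
H\"older's inequality for $\M$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:model}
Let $\phi(x)=1_{<0}(x)$ or $\phi(x)=e^{-ix}$, and let $Z:=[\phi(U),Q]g(U)$. For every word $w$,
\[
\tr Z^*wZ\simeq\tr\widehat Z^*\widehat w\widehat Z .
\]
\end{lemma}

\begin{proof}
We first show that, for any two words,
\begin{equation}\label{eq:words}
\tr(w_1Dw_2D)\simeq\tr(\widehat w_1\widehat D\widehat w_2\widehat D).
\end{equation}

Consider a word in $U^{\pm1}$ and $Q$ only. It can be written as $w=Q_{n_1}\cdots Q_{n_k}U^m$. Let $\nu(n):=1$ for $n\ge1$ and $\nu(n):=0$ otherwise, and put $w^\circ:=Q_{\nu(n_1)}\cdots Q_{\nu(n_k)}$. The difference $Q_n-Q_{\nu(n)}$ is a signed sum of operators $U^lDU^{-l}$ with $l\ne0$. So $DQ_n\simeq DQ_{\nu(n)}$ by Lemma~\ref{lem:orth}. The identities
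\[
DQ_0=(1-Q_1)D,\qquad DQ_1=(1-Q_0)D
\]
allow us to move $D$ through any polynomial in $Q_0$ and $Q_1$. We move it from left to right, replacing one factor at a time, and finally use $DU^mD\simeq0$ for $m\neq0$. This gives $DwD\simeq\delta_{m0}\,Dw^\circ D$. Applying this twice, with cyclicity of the trace, yields
\[
\tr(w_1Dw_2D)\simeq\delta_{m_10}\,\delta_{m_20}\tr(w_1^\circ Dw_2^\circ D).
\]
In the model, $\widehat D=\mathcal P_0\otimes D$, where $\mathcal P_0$ projects onto the constants. The operator $\widehat Q_n$ acts on the range of $\mathcal P_0\otimes1$ as $Q_{\nu(n)}$. Hence the last expression equals the right-hand side of \eqref{eq:words}.

For a general word $w$ and $\varepsilon>0$, we claim that there is a polynomial $w'$ in $U^{\pm1}$ and $Q$ with
\begin{equation}\label{eq:approx}
\limsup_{L\to\infty}\M\big[\|(w-w')D\|_2^2+\|(\widehat w-\widehat w')\widehat D\|_2^2\big]<\varepsilon .
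\end{equation}
We use induction on the length. A new factor $Q$ on the left is harmless, so it suffices to approximate $\psi(U)w'D$ for a fixed polynomial $w'$. Choose trigonometric polynomials $\psi'$ and $\chi$ such that $|\psi-\psi'|^2\le\chi$ everywhere and $\int_\T\chi$ is small. By the case already proved,
\[
\|(\psi-\psi')(U)w'D\|_2^2\le\tr\{Dw'^*\chi(U)w'D\}\simeq\|\chi^{1/2}\widehat w'\widehat D\|_2^2\le C(w')\,\|D\|_2^2\int_\T\chi .
\]
The last inequality holds because $\widehat w'\widehat D$ is a finite sum of terms $u^l\mathcal P_0\otimes BD$ with $\|B\|\le C(w')$. It also bounds the corresponding error in the model. Since $\M\|D\|_2^2\le C$, this proves \eqref{eq:approx}. The Cauchy--Schwarz inequality now gives \eqref{eq:words} for all words.

It remains to approximate $Z=[(\phi g)(U),Q]-\phi(U)[g(U),Q]$. Let $\psi\in H^1(\R)$ have unitary Fourier transform $\tilde\psi$ on $\R$ and Fourier coefficients $\psi_n$ on $\T$. Computing $\|[\psi,\mathcal P]\|_2^2$ in both representations shows that
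\[
|\psi|_*^2:=\int_\R\d r\,|r|\,|\tilde\psi(r)|^2=2\pi\sum_n|n|\,|\psi_n|^2 .
\]
In the model, $\|[\psi,\widehat Q]\|_2^2=(2\pi)^{-1}|\psi|_*^2\|D\|_2^2$. For the original pair, Plancherel's theorem in $E$ and $\|\Delta_t\|_2^2\le\|\Delta_t\|_1\le|t|\|K\|_1$ give
\[
\int_\R\d E\,\|[\psi(U),Q]\|_2^2=\eta\int_\R\d r\,|\tilde\psi(r)|^2\|\Delta_{r/\eta}\|_2^2\le\|K\|_1|\psi|_*^2 .
\]
The function $\phi g$ lies in $H^1(\R)$. So do the partial sums of its Fourier series on $\T$, up to additive constants, and they converge to $\phi g$ in $|\cdot|_*$. The commutator of $Q$ with a trigonometric polynomial in $U$, such as $g(U)$, is a linear combination of terms $U^lDU^m$. Thus $Z$ is approximated in $\M\|\cdot\|_2^2$, uniformly in $L$, by linear combinations of terms $w_1Dw_2$. The same combinations approximate $\widehat Z$. Now \eqref{eq:words} implies the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:univ}}

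Let $A=f(H)$ with $f\in\mathcal F$, and write $B(t):=e^{itA}Be^{-itA}$. For $\ell\in{}]L,2L]$ put
\[
Q^\ell:=1_{\Lambda_\ell}=1_{<\ell}(X),\qquad\Delta_t^\ell:=Q^\ell(t)-Q^\ell,\qquad T_t:=X(t)-X=-\int_L^{2L}\d\ell\,\Delta_t^\ell .
\]
Theorem~\ref{thm:abs} applies to $(A,Q^\ell)$ with $N=L^{d-1}$, uniformly in $\ell$. We use the average
\[
\langle\,\cdot\,\rangle:=\frac1{L^d\ln L}\int_L^{2L}\d\ell\int_1^L\frac{\d t}{t^2}\,[\,\cdot\,]
\qquad\text{and}\qquad
\Theta_L:=\frac1{L^d\ln L}\int_1^L\frac{\d t}{t^2}\,\|T_t\|_1 .
\]

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
We may assume $h(1)=0$. Let $\Phi\in C([0,1])$ satisfy $\Phi(\tau)=o(\tau^q)$ as $\tau\searrow0$. For every $\varepsilon>0$,
\begin{equation}\label{eq:01}
|\Phi(\tau)-\tau\Phi(1)|\le\varepsilon\tau^q+C_\varepsilon\,\tau(1-\tau).
\end{equation}
The algebra of two projections gives $\tr\{(\Delta_t^\ell)^2-(\Delta_t^\ell)^4\}=\|[Q^\ell,Q^\ell(t)]\|_2^2$. By Lemma~\ref{lem:commute} below, the average $\langle\cdot\rangle$ of this quantity tends to zero.

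(i) Take $f(x)=x$ near $J$. By \eqref{eq:moments}, the mean over $\ell$ of $\M\tr(D^2-D^4)$ also tends to zero. We apply \eqref{eq:static} to $h-4\pi^2I(h)s$. For this test function, $I_\tau$ takes the value $I_\tau(h)-\tau I_1(h)$. So \eqref{eq:01} and \eqref{eq:apD} yield \eqref{eq:univ}.

(ii) If $f'(E)>0$, then $1_{<f(E)}(A)=1_{<E}(H)$. A change of variables in \eqref{eq:dynamic}, followed by \eqref{eq:01} and \eqref{eq:apP}, gives
\[
\frac{\mathcal S_L(H)}{L^d\ln L}=2\pi I(h)\,\langle\|\Delta_t^\ell\|_2^2\rangle+o(1).
\]
The choice $\Phi(\tau)=\sqrt\tau$ in \eqref{eq:01} shows that $\langle\|\Delta_t^\ell\|_2^2\rangle=\langle\|\Delta_t^\ell\|_1\rangle+o(1)\ge\Theta_L+o(1)$. The opposite inequality is part of Lemma~\ref{lem:commute}.
\end{proof}

\begin{lemma}\label{lem:commute}
As $L\to\infty$ we have $\langle\|[Q^\ell,Q^\ell(t)]\|_2^2\rangle\to0$ and $\langle\|\Delta_t^\ell\|_2^2\rangle\le\Theta_L+o(1)$.
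\end{lemma}

\begin{proof}
We first show that $X$ and $X(t)$ almost commute on most time scales:
\begin{equation}\label{eq:XX}
\int_1^L\frac{\d t}{t^5}\,\|[X,T_t]\|_2^2=o(L^d\ln L).
\end{equation}
Let $\ad:=[X,\cdot\,]$ and $v:=i[A,X]$. Then $T_t=t\bar v_t$ with $\bar v_t:=t^{-1}\int_0^t\d r\,v(r)$. The function $X$ is Lipschitz, uniformly in $L$, and constant outside $\Lambda_{2L}$. So \eqref{eq:local} implies, for all $k\ge0$ and $p>0$,
\begin{equation}\label{eq:v}
\|\ad^kv\|\le C,\qquad\|\ad^kv\|_p^p\le CL^d .
\end{equation}
In particular $\Theta_L\le C$. Duhamel's formula gives $\|\ad^ke^{itA}\|\le C(1+|t|)^k$, whence $\|\ad^k\bar v_t\|_2\le C(1+t)^kL^{d/2}$. Fix $\varepsilon\in{}]0,1[$ and apply $\|\ad B\|_2^2\le\|B\|_2\|\ad^2B\|_2$ to $B=\bar v_t-\bar v_{\varepsilon t}$. For $t\ge1$ this yields
\[
t^{-2}\|\ad\bar v_t\|_2^2\le C(\varepsilon^2+t^{-2})L^d+CL^{d/2}\|\bar v_t-\bar v_{\varepsilon t}\|_2 .
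\]
Put $m(r):=(e^{ir}-1)/(ir)$. The spectral theorem for the unitary group $B\mapsto B(t)$ on the Hilbert--Schmidt class gives
\[
\int_0^\infty\frac{\d t}t\,\|\bar v_t-\bar v_{\varepsilon t}\|_2^2\le\|v\|_2^2\int_0^\infty\frac{\d r}r\,|m(r)-m(\varepsilon r)|^2\le C_\varepsilon L^d .
\]
The left-hand side of \eqref{eq:XX} is therefore at most $L^d(C\varepsilon^2\ln L+C_\varepsilon\sqrt{\ln L})$, which proves \eqref{eq:XX}.

Next we smooth the projections. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $]-\infty,0]$ and $\chi=1$ on $[1,\infty[$. For $\delta>0$ put $\psi_\ell(x):=\chi((\ell-x)/(\delta t))$ and $b_\ell:=Q^\ell-\psi_\ell(X)$. Then $\int_L^{2L}\d\ell\,b_\ell^2\le\delta t\,1_{\Lambda_{2L}}$, so $\langle\|b_\ell\Pi\|_2^2\rangle\le C\delta$ by \eqref{eq:local}.

The operator $e^{itA}-e^{ita}$ vanishes on the range of $1-\Pi$. Hence $\|b_\ell(\pm t)-b_\ell\|_2\le4\|b_\ell\Pi\|_2$. For any multiplication operator $b$ with $\|b\|\le1$, it follows that both $[b,b_\ell(t)]$ and $[b_\ell,b(t)]$ have Hilbert--Schmidt norm at most $8\|b_\ell\Pi\|_2$. In both assertions we may therefore replace $Q^\ell$ by $\psi_\ell(X)$, at the cost of $C\sqrt\delta$ in $\langle\|\cdot\|_2^2\rangle^{1/2}$.

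For the first assertion we use \eqref{eq:lip}, and then the bound $\int\d\ell\,|\psi_\ell(x)-\psi_\ell(x')|^2\le C|x-x'|^2/(\delta t)$ on the integral kernel of $[\psi_\ell(X),T_t]$. This gives
\[
\int\d\ell\,\|[\psi_\ell(X),\psi_\ell(X(t))]\|_2^2\le\frac C{(\delta t)^2}\int\d\ell\,\|[\psi_\ell(X),T_t]\|_2^2\le\frac C{(\delta t)^3}\|[X,T_t]\|_2^2 .
\]

For the second assertion let $\kappa(r):=|\int\d x\,\chi'(x)e^{-irx}|^2\le1$. By Plancherel's theorem in $\ell$,
\[
\int_\R\d\ell\,\|\psi_\ell(X(t))-\psi_\ell(X)\|_2^2=\frac1{2\pi}\int_\R\frac{\d r}{r^2}\,\kappa(\delta tr)\,\|e^{irX(t)}e^{-irX}-1\|_2^2 .
\]
Duhamel's formula gives $\|e^{irX(t)}e^{-irX}-e^{irT_t}\|_2\le\frac12r^2\|[X,T_t]\|_2$. Moreover, $\frac1{2\pi}\int\d r\,r^{-2}\|e^{irT_t}-1\|_2^2=\|T_t\|_1$. So the square root of the last display is at most
\[
\|T_t\|_1^{1/2}+C(\delta t)^{-3/2}\|[X,T_t]\|_2 .
\]
Both assertions follow from \eqref{eq:XX} on letting $L\to\infty$ and then $\delta\searrow0$.
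\end{proof}

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Formula \eqref{eq:ratio} follows from \eqref{eq:univ} and Markov's inequality. As a function of $s=\lambda(1-\lambda)$, the entropy $h_1$ has the derivative $2r^{-1}\operatorname{artanh}r$ with $r=\sqrt{1-4s}$, so it is concave. Hence $I_\tau(h_1)\ge\tau I(h_1)=I_\tau(\pi^2s/3)$. Now apply Theorem~\ref{thm:main} to $h_1-\pi^2s/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:interface}]
Choose $A=f(H)$ as in the proof of Theorem~\ref{thm:main}. By \eqref{eq:static}, \eqref{eq:apD} and the approximation of Step~(iii), it suffices to show the following for all $n\ge1$ and small $\varepsilon>0$. Uniformly in $\eta\in[L^{-1+3\varepsilon},L^{-\varepsilon}]$,
\begin{equation}\label{eq:faces}
L^{1-d}\tr D_z^{2n}\longrightarrow\frac2{(2\pi)^{d-1}}\int_{|k|^2<E}\d k\,\big[\tau(E-|k|^2)^n+2d-1\big]\qquad\text{in }L^1(J).
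\end{equation}

We have $U_z=\mathrm{const}+u_z(H)$. The function $u_z$ vanishes above a fixed energy and satisfies $|u_z^{(m)}|\le C_m\eta^{-m}$ and $\int_J\d E\,|u_z|^2\le C\eta$. For a unit cube $\Gamma$ we have $\|D_z1_\Gamma\|_p\le2\|u_z(H)^*1_\Gamma\|_p$ for $p\ge1$. So \eqref{eq:local} gives
\begin{equation}\label{eq:cube}
\|D_z1_\Gamma\|_1\le C,\qquad\int_J\d E\,\tr(1_\Gamma D_z^{2n})\le C\eta .
\end{equation}

We use the Helffer--Sj\"ostrand formula and the Combes--Thomas estimate, as in \cite{GeKl}. They bound the block of $u_z(H)$ between two sets at distance $r$ by $C_m\eta^{-2}(\eta r)^{-m}$ in operator norm, for every $m$. By the resolvent identity, the same bound holds for the change of $u_z(H)1_\Omega$ when $V$ is modified at distance $r$ from $\Omega$. We combine this with the first bound in \eqref{eq:cube}. It follows that $\tr(1_\Gamma D_z^{2n})=\|D_z^n1_\Gamma\|_2^2$ changes by at most $C_m\eta^{-C}(\eta r)^{-m}$ when $V$ and $Q$ are modified at distance $r$ from $\Gamma$.

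Take $r=L^\varepsilon/\eta$. Since $D_z=0$ for $Q=0$ and $Q=1$, the cubes farther than $r$ from $\partial\Lambda_L$ are negligible in total. By \eqref{eq:cube}, those within distance $Cr$ of the $(d-2)$-dimensional edges contribute $O(\eta r^2L^{d-2})=O(L^{d-1-\varepsilon})$ in $L^1(J)$. For all other cubes we may replace $\Lambda_L$ by a half-space. The potential is then $V_1(x_1)$ for the face $x_1=0$ and zero for the other $2d-1$ faces.

For a half-space, the trace per unit area is $(2\pi)^{1-d}\int\d k\,\tr D_{z,k}^{2n}$. Here $D_{z,k}$ is built from $f(H_1+|k|^2)$ and the half-line, with $H_1:=-\d^2/\d x^2+V_1$. It vanishes for large $|k|$. The off-diagonal block of the resolvent of $H_1$ has rank one. In terms of the Weyl functions $m_\pm$ of the two half-lines, the only transmission eigenvalue is
\[
\tau(z)=\frac{4\operatorname{Im}m_+(z)\operatorname{Im}m_-(z)}{|m_+(z)+m_-(z)|^2}.
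\]
As $\eta\searrow0$, it tends to the transmission probability for $E>0$ and to zero for almost every $E<0$. Comparing singular values as in the proof of Theorem~\ref{thm:main}, we find
\[
\tr D_{z,k}^{2n}=2\tau(z-|k|^2)^n+O(\eta)\big(1+\|D_{z,k}\|_1\big).
\]
Now \eqref{eq:faces} follows from \eqref{eq:apD} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
Let $v_0:=i[f(H_0),X]$. The operator $f(H)-f(H_0)$ is compact. Hence, for fixed $n-m$, its blocks between $\Gamma_n$ and $\Gamma_m$ tend to zero as $|n|\to\infty$. By \eqref{eq:local} they do so in trace norm, with a summable majorant. Therefore $\|v-v_0\|_1=o(L^d)$, and
\begin{equation}\label{eq:upper}
\|\bar v_t\|_1\le\|v\|_1=\|v_0\|_1+o(L^d).
\end{equation}

Let $\mathsf p:=-i\nabla$ and $b_j(\xi):=\partial_jf(|\xi|^2)\in C_c^\infty(\R^d)$. We have $X(x)=LX_1(x/L)$, where $X_1$ is Lipschitz and $\nabla X_1$ has compact support away from the origin. The difference quotients of $X_1$ converge in $L^2$, so the integral kernel of $v_0$ shows that
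\begin{equation}\label{eq:v0}
\Big\|v_0-\sum_j(\partial_jX_1)(x/L)\,b_j(\mathsf p)\Big\|_2=o(L^{d/2}).
\end{equation}
In particular, $\|v_0\|_1\ge\|v_0\|_2^2/\|v_0\|\ge c'L^d$ for some $c'>0$ and all large $L$.

Now assume $V=O(|x|^{-\beta})$, and let $0<\theta<\min\{1,3\beta/2\}$. We claim that
\begin{equation}\label{eq:conserve}
\sup_{0\le t\le L^\theta}\|v(t)-v\|_2=o(L^{d/2}).
\end{equation}
By \eqref{eq:v0} and density in $L^2$, it suffices to prove this with $v$ replaced by $\varrho_Lb(\mathsf p)$. Here $b\in C_c^\infty(\R^d)$, $\varrho\in C_c^\infty(\R^d\setminus\{0\})$ and $\varrho_L:=\varrho(\cdot/L)$. Choose $\varrho'\in C_c^\infty(\R^d\setminus\{0\})$ equal to one on the support of $\varrho$. Let $V_L$ be the restriction of $V$ to the support of $\varrho_L'$, and put $\lambda:=L^{-\beta}$. Then $\|V_L\|_\infty\le C\lambda$ and $\|V_L\|_{L^2}\le C\lambda L^{d/2}$.

Define $G$ by $[H_0,G]+i\lambda G=-[V_L,b(\mathsf p)]$. In momentum space its kernel has the modulus
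\[
|G(\xi+k,\xi)|=(2\pi)^{-d/2}\,|\tilde V_L(k)|\,\frac{|b(\xi+k)-b(\xi)|}{\big|2\xi\cdot k+|k|^2+i\lambda\big|}.
\]
For bounded $k$, the numerator of the fraction is $O(|k|)$ and has bounded support in $\xi$. Integrating first in the direction of $k$, we see that the $\xi$-integral of the squared fraction is $O(|k|/\lambda)$. For large $k$, the denominator is at least $|k|^2/2$ on the support of the numerator. Hence
\[
\|(1+|\mathsf p|)G\|_2^2+\|G(1+|\mathsf p|)\|_2^2\le C\lambda^{-1}\|V_L\|_{L^2}^2\le C\lambda L^d .
\]
The operator $B:=\varrho_L(b(\mathsf p)+G)\varrho'_L$ therefore satisfies $\|B-\varrho_Lb(\mathsf p)\|_2=o(L^{d/2})$. Moreover,
\[
[H,B]=\varrho_L\big([V_L,G]-i\lambda G\big)\varrho_L'+[H_0,\varrho_L](b(\mathsf p)+G)\varrho_L'+\varrho_L(b(\mathsf p)+G)[H_0,\varrho_L'],
\]
so $\|[H,B]\|_2\le C(\lambda^{3/2}+L^{-1})L^{d/2}$. By \eqref{eq:lip}, $\|B(t)-B\|_2\le Ct(\lambda^{3/2}+L^{-1})L^{d/2}$. This proves \eqref{eq:conserve}.

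For $\varepsilon>0$ put $Y:=v/\max\{|v|,\varepsilon\}$. By \eqref{eq:v},
\[
\|Y\|\le1,\qquad\|Y\|_2\le CL^{d/2}/\varepsilon,\qquad\tr Yv\ge\|v\|_1-\sqrt\varepsilon\,\|v\|_{1/2}^{1/2}\ge\|v\|_1-C\sqrt\varepsilon L^d .
\]
We combine $\|\bar v_t\|_1\ge\tr Y\bar v_t$ with \eqref{eq:conserve} and let $\varepsilon\searrow0$ after $L\to\infty$. This gives
\begin{equation}\label{eq:lower}
\|\bar v_t\|_1\ge\|v_0\|_1-o(L^d)\qquad\text{uniformly for }1\le t\le L^\theta .
\end{equation}
Finally, we insert \eqref{eq:upper} and \eqref{eq:lower} into \eqref{eq:motion}. For $V=0$ every $\theta<1$ is allowed, so $\mathcal S_L(H_0)=2\pi I(h)\|v_0\|_1\ln L+o(L^d\ln L)$. Both assertions follow.
\end{proof}

\begin{remark}
Theorem~\ref{thm:abs} uses nothing about the operator or the region beyond \eqref{eq:hyp}. For instance, it applies to bounded nearest-neighbour Hamiltonians on any graph of bounded degree, with or without a magnetic field. In that case $Q$ may be the indicator function of any finite set with at most $N$ boundary edges and at most $NL$ vertices.
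\end{remark}

\end{document}
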